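\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\SSS}{\mathbb S}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathscr F}
\newcommand{\WW}{\mathscr W}
\newcommand{\MM}{\mathcal M}
\newcommand{\JJ}{\mathcal J}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Order by disorder, without reflections]{Order by disorder, without reflections,\\ in the XY pyrochlore antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
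\maketitle

\begin{quote}\footnotesize
\textbf{Abstract:} We prove that the classical nearest-neighbor model of the magnet Er$_2$Ti$_2$O$_7$ has long-range order at low temperatures, for almost all couplings in its XY regime. The ground states form an accidentally degenerate circle. On an open set of couplings that meets the experimental error bars, thermal fluctuations select precisely the six so-called $\psi_2$ directions. The proof rests on a general theorem in dimensions $d\ge2$: if the spin-wave free energy on a sphere of ground states has finitely many minima, then every ergodic Gibbs state is concentrated near one of them. Neither reflection positivity nor a cluster expansion is used.
\end{quote}

\section{Introduction}

\subsection{Background}
A frustrated magnet may have many more ground states than its symmetries require. At positive temperature these states are no longer on an equal footing, because the spin waves above some of them are softer and carry more entropy. The resulting selection is called order by disorder \cite{Villain,Shender,Henley}. The usual recipe is to compute the free energy of harmonic fluctuations as a function on the ground-state manifold and to declare its minimizers the phases of the system.

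Biskup, Chayes and Kivelson \cite{BCK} turned this recipe into a proof for the $J_1$--$J_2$ antiferromagnet on $\Z^2$. Their idea is that the calculation only has to be trusted inside a block. A large block that sits near a wrong ground state loses free energy in proportion to its volume, and a Peierls argument can be run on such losses. To multiply the losses of different blocks they use chessboard estimates. The same scheme has since handled orbital models \cite{BCN,BK2} and large quantum spins \cite{BCS}; see \cite{Biskup} for a review.

Chessboard estimates require reflection positivity, which is a fragile algebraic property. It is typically unavailable in magnets with strong spin-orbit coupling, where a reflection of the lattice also turns the spins lying in the mirror plane. These are, unfortunately, the materials in which accidental degeneracies are most robust.

\subsection{Foreground}
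The leading experimental example of order by disorder is Er$_2$Ti$_2$O$_7$ \cite{Champion,ZGHM,Savary}. Its magnetic ions form the pyrochlore lattice, a network of corner-sharing tetrahedra. Each site belongs to one ``up'' and one ``down'' tetrahedron, and each tetrahedron has one site in each of four face-centered cubic sublattices $0,1,2,3$. A bond has type $a=0$ if it joins the sublattices $01$ or $23$, type $1$ for $02$ or $13$, and type $2$ for $03$ or $12$. We put $\gamma_{ij}=\gamma_a=e^{2\pi\ii a/3}$ on bonds of type $a$.

Each site carries a unit vector $S_i\in\R^3$, written in the customary local frame, and $S^\pm=S^x\pm\ii S^y$. The most general nearest-neighbor exchange allowed by the symmetries of the crystal is \cite{Savary}
\begin{multline}\label{Ham}
\HH=\sum_{\langle i,j\rangle}\Bigl\{J_{zz}S_i^zS_j^z-2J_\pm\re(S_i^+S_j^-)+2J_{\pm\pm}\re(\gamma_{ij}S_i^+S_j^+)\\
-2J_{z\pm}\re\bigl[\bar\gamma_{ij}(S_i^zS_j^++S_j^zS_i^+)\bigr]\Bigr\}.
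\end{multline}
The XY regime is the set $\JJ\subset\R^4$ of couplings $J$ with
\begin{equation}\label{JJ}
-2J_\pm<J_{zz}<6J_\pm,\qquad |J_{\pm\pm}|<2J_\pm,\qquad 4J_{z\pm}^2<(6J_\pm-J_{zz})(2J_\pm+J_{\pm\pm}).
\end{equation}
For $J\in\JJ$ the energy is minimized by the circle of configurations
\begin{equation}\label{circle}
S_i\equiv(\cos\alpha,\sin\alpha,0).
\end{equation}
(The local frames are staggered, so these are antiferromagnetic states.) In general the Hamiltonian has only discrete symmetries, and they act on the circle by $\alpha\mapsto\pm\alpha+k\pi/3$. The six states $\alpha=k\pi/3$ are known as $\psi_2$, and the six states halfway between them as $\psi_3$. The material is found in $\psi_2$.

The purpose of this paper is to prove that fluctuations do order the model \eqref{Ham}, and to identify the selected states.

\subsection{Order by disorder}
Entropic selection in easy-plane pyrochlores was proposed in \cite{BGR} and tied to Er$_2$Ti$_2$O$_7$ in \cite{Champion}. For the Hamiltonian \eqref{Ham} it has been supported by spin-wave calculations and simulations \cite{ZGHM,Savary,WHG,MSG,Yan}. We know of no proof, for any $J\in\JJ$ with $J_{\pm\pm}\ne0$, even that the model has a phase transition.

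Three obstacles stand in the way. First, there is no apparent reflection positivity. Second, the harmonic spectrum is gapless and the ground states form a continuum, so the Pirogov-Sinai theory for continuous spins \cite{DZ} does not apply. Third, neighboring phases are related by a rotation of the \emph{lattice}. One therefore cannot erase a contour by transforming the spins inside it, as is done in Crawford's work on random-field induced order \cite{Crawford}.

We keep the block calculation of \cite{BCK} and replace the chessboard estimates. The replacement says that a region of any shape, whose boundary looks like one of the candidate phases, has a partition function that exceeds its bulk value by at most a small surface term. In Pirogov-Sinai theory such a bound is obtained from cluster expansions \cite{Zahradnik,BI}. Here it comes from a short induction. In a smallest region violating the bound, contours are automatically rare. Pieces of that region can then be fitted together to fill space with more than the maximal possible pressure.

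Several ingredients are borrowed. Blocks longer than the correlation length are familiar from Kac models \cite{LMP}. Our bound on the cost of an interface is of Modica-Mortola type \cite{Modica}. The gluing lemma combines De Giorgi's slicing with the projection trick of Hardt, Kinderlehrer and Lin \cite{HKL}. Space is filled using Matheron's dead leaves model \cite{Matheron} and Shearer's entropy inequality \cite{CGFS}. The passage to all invariant Gibbs states follows the approach of \cite{BK1,HP}.

\section{Main results}

\subsection{Phase coexistence}
We begin with a general class of models on $\Z^d$, $d\ge2$. Each site $x$ carries $m$ unit vectors from $\R^n$, $n\ge2$. Thus $S_x\in\SSS=(S^{n-1})^m\subset\R^{nm}$, and $\SSS$ is equipped with its uniform probability measure. Translates of $Q=\{0,1\}^d$ will be called \emph{cubes}. The Hamiltonian is $\HH=\sum_xh_x$, where $h_x=h(S_{x+Q})$ and $h$ is a $C^3$ function. Gibbs states are defined by the DLR equations \cite{Georgii}, and ``ergodic'' means translation invariant and ergodic.

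Throughout, $c$ and $C$ denote positive constants that depend only on the model. Our first assumption describes the ground states.

\smallskip
\noindent\textbf{(A1)} There is a linear subspace $\mathcal E\subset\R^{nm}$, $\dim\mathcal E\ge2$, such that the sphere $\MM=\{v\in\mathcal E\colon|v|^2=m\}$ lies in $\SSS$ and
\begin{equation}\label{A1}
c\min_{g\in\MM}\sum_{x\in Q}|S_x-g|^2\le h(S_Q)\le C_1\min_{g\in\MM}\sum_{x\in Q}|S_x-g|^2 .
\end{equation}

Given $g\in\MM$, write $S_x=\exp_g(\varphi_x)$ with $\varphi_x$ in the tangent space of $\SSS$ at $g$. The quadratic part of $\HH$ is a translation-invariant form $\frac12\langle\varphi,A_g\varphi\rangle$. By \eqref{A1}, its symbol obeys $c|k|^2\le\widehat A_g(k)\le C$. The \emph{spin-wave free energy} is
\begin{equation}\label{F}
F(g)=\frac12\int_{[-\pi,\pi]^d}\frac{\dd k}{(2\pi)^d}\,\log\det\widehat A_g(k).
\end{equation}

\noindent\textbf{(A2)} $F$ attains its minimum $F_\star$ on a finite set $\MM_\star=\{g_1,\dots,g_q\}$, and for some $c_0>0$ and $s\ge1$ we have $F(g)-F_\star\ge c_0\dist(g,\MM_\star)^s$ on $\MM$.

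\begin{theorem}\label{thm1}
Assume {\rm(A1)} and {\rm(A2)}. There are $\beta_0<\infty$ and $c>0$ such that the following holds for $\beta\ge\beta_0$. For every ergodic Gibbs state $\langle-\rangle_\beta$ there is a $j\in\{1,\dots,q\}$ with
\begin{equation}\label{main}
\bigl\langle|S_x-g_j|^2\bigr\rangle_\beta\le\beta^{-c},\qquad x\in\Z^d.
\end{equation}
Consequently, every translation-invariant Gibbs state satisfies $\langle|S_x-S_y|^2\rangle_\beta\le4\beta^{-c}$ for all $x$ and $y$.
\end{theorem}

No symmetry is assumed here. When the minimizers are all related by symmetries of $\HH$, each of them gives rise to a Gibbs state, because at least one ergodic state exists. This is how we obtain coexistence for \eqref{Ham}. Let us say that a Gibbs state of that model \emph{points along} $\alpha$ if $\langle|S_i-(\cos\alpha,\sin\alpha,0)|^2\rangle_\beta\le\beta^{-c}$ at every site.

\begin{theorem}\label{thm2}
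There is a relatively closed set $\mathcal N\subset\JJ$ of Lebesgue measure zero with the following properties.
\begin{enumerate}
\item[(1)] For each $J\in\JJ\setminus\mathcal N$ there is a $c>0$ such that, for all large $\beta$, the model \eqref{Ham} has at least six distinct ergodic Gibbs states. Every ergodic Gibbs state points along a minimizer of $F$.
\item[(2)] Each $J\in\JJ$ with $J_{z\pm}=0$ and $J_{\pm\pm}\ne0$ has a neighborhood, disjoint from $\mathcal N$, in which the directions that occur in {\rm(1)} are exactly
\[
\alpha\in\tfrac\pi3\Z\quad\text{if }J_{\pm\pm}>0,\qquad\qquad \alpha\in\tfrac\pi6+\tfrac\pi3\Z\quad\text{if }J_{\pm\pm}<0 .
\]
\end{enumerate}
\end{theorem}

The Gibbs state is unique at high temperatures, so this is a genuine phase transition. It breaks time reversal and the three-fold rotation of the crystal.

The couplings fitted to neutron data in \cite{Savary} are, in units of $10^{-2}$\,meV,
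\[
J_\pm=6.5\pm0.75,\quad J_{\pm\pm}=4.2\pm0.5,\quad J_{zz}=-2.5\pm1.8,\quad J_{z\pm}=-0.88\pm1.5 .
\]
This box lies in $\JJ$, so part (1) applies at almost every point of it. Part (2) gives $\psi_2$ order on an open subset containing its slice $J_{z\pm}=0$.

Let us also say what is not proved. The spins are classical. We do not estimate the size of the neighborhoods in (2), and so we make no claim about the central value $J_{z\pm}=-0.88$ in particular. We also do not show that there is only one ergodic state per direction.

\subsection{Outline of the proof}
The argument uses two lengths: a small power $\ell$ of $\beta$, and a length $L$ somewhat above the correlation length $\sqrt\beta$. It has three parts.
\begin{enumerate}
\item[(1)] On the scale $\ell$, a configuration of moderate energy is close to a single ground state $g$. Its free energy is given by $F(g)$ with a polynomially small error.
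\item[(2)] Call a block of side $2L$ good if, on average, its spins are within a small distance $\kappa$ of one $g_j$. A bad block either spends much of its volume away from $\MM_\star$ or contains an interface. By the isoperimetric inequality it then loses roughly $\kappa^{1-1/d}\sqrt\beta L^{d-1}$ in free energy.
\item[(3)] Two regions whose boundaries are good, and of the same type, can be glued at a cost of roughly $\kappa\sqrt\beta L^{d-1}$ per block.
\end{enumerate}
The cost in (3) is much smaller than the loss in (2), and this is what drives the induction. Section~\ref{sec3} contains part (1) and the minimization of $F$ for the pyrochlore lattice. Section~\ref{sec4} contains the rest.

\section{Spin-wave calculations}\label{sec3}

From now on $\beta$ is assumed to be sufficiently large.

\subsection{Harmonic approximation}
For a finite $A\subset\Z^d$, let $\HH_A$ be the sum of the $h_x$ over the cubes contained in $A$. Let $Z_A=\int e^{-\beta\HH_A}\dd S$, and let $Z_A(\mathcal A)$ be the same integral restricted to an event $\mathcal A$. We also need the Hamiltonian pinned to $g_j$,
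\[
\HH_A^j=\HH_A+C_1\sum_{x\colon x+Q\not\subset A}\ \sum_{y\in(x+Q)\cap A}|S_y-g_j|^2,
\]
and its partition function $Z_A^j$. For disjoint $A$ and $A'$, the bounds \eqref{A1} give
\begin{equation}\label{additive}
Z_A^jZ_{A'}^j\le Z^j_{A\cup A'}\le Z_{A\cup A'}\le Z_AZ_{A'}.
\end{equation}
The pressure $p=p(\beta)$ is the limit of $|A|^{-1}\log Z_A$ along growing boxes. Set
\begin{equation}\label{scales1}
\ell=\bigl\lceil\beta^{1/(9d)}\bigr\rceil\qquad\text{and}\qquad\Delta=\ell^d\beta^{-1/2}.
\end{equation}
As in \cite{BCK}, the deviation scale is chosen so that $\beta\Delta^2$ is large while $\beta\Delta^3$ is small. In fact $\beta\Delta^3\ell^d\to0$.

A \emph{cell} is a box $R$ all of whose sides have $\ell$ or $2\ell$ sites. It is \emph{calm} if $\beta\HH_R\le|R|\log^2\beta$. Write $\delta(v)=\dist(v,\MM_\star)$ and define the \emph{excess} of $R$ by
\begin{equation}\label{excess}
\xi_R=\begin{cases}c_0\max_{x\in R}\delta(S_x)^s,&\text{if $R$ is calm},\\ \beta\HH_R/(2|R|),&\text{otherwise}.\end{cases}
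\end{equation}

\begin{theorem}\label{thm3}
Let $\epsilon=C\ell^{-1}\log\beta$ with $C$ large enough. Then for every cell $R$ and every $j$,
\begin{equation}\label{cell}
\int e^{-\beta\HH_R+|R|\xi_R}\dd S\le e^{(p+\epsilon)|R|}\qquad\text{and}\qquad Z_R^j\ge e^{(p-\epsilon)|R|}.
\end{equation}
Moreover, the spins of a calm cell are all within $o(\Delta)$ of a single point of $\MM$.
\end{theorem}

The second result of this section locates the minima for the model \eqref{Ham}. There we regard $F$ as a function of the angle in \eqref{circle}.

\begin{theorem}\label{thm4}
For $J\in\JJ$, the Hamiltonian \eqref{Ham} can be written in the form required by {\rm(A1)}, with $\MM$ the circle \eqref{circle}. The function $F$ is real analytic in $(\alpha,J)\in\R\times\JJ$. If $J_{z\pm}=0$ and $J_{\pm\pm}\ne0$, then
\begin{equation}\label{sixfold}
F(\alpha)-F(\alpha_\star)\ge c\,\bigl(1-\cos6(\alpha-\alpha_\star)\bigr),
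\end{equation}
where $\alpha_\star=0$ for $J_{\pm\pm}>0$ and $\alpha_\star=\pi/6$ for $J_{\pm\pm}<0$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm3}}
Let $A_g^R$ be the Hessian of $\HH_R$ at $g$. To control its zero modes we add a mass $\zeta=\ell^{-3d}$.

\begin{lemma}\label{lemdet}
Uniformly in $g\in\MM$ and in the cell $R$,
\[
\tfrac12\log\det(A_g^R+\zeta)=|R|F(g)+O(\ell^{d-1}\log\beta).
\]
\end{lemma}

\begin{proof}
If two symmetric matrices have spectra in $[\zeta,C]$ and differ by rank $r$, then their log-determinants differ by at most $r\log(C/\zeta)$, by interlacing. Tile a large torus by $N$ translates of $R$. The Hessian on the torus differs from the direct sum of the $N$ cell Hessians by rank $O(N\ell^{d-1})$. Diagonalizing it by the Fourier transform and letting the torus grow, we get
\[
\log\det(A_g^R+\zeta)=|R|\int\frac{\dd k}{(2\pi)^d}\log\det\bigl(\widehat A_g(k)+\zeta\bigr)+O(\ell^{d-1}\log\beta).
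\]
Removing $\zeta$ changes the integral by at most $C\int\log(1+C\zeta|k|^{-2})\dd k\le C\sqrt\zeta\le C/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By \eqref{A1}, $C\HH_R$ dominates the sum of $|S_x-S_y|^2$ over the bonds of $R$, and also each $\dist(S_x,\MM)^2$. Any two sites of $R$ are joined by a path of length $O(\ell)$. So in a calm cell all spins are within $C\ell^{(d+1)/2}\beta^{-1/2}\log\beta=o(\Delta)$ of one point of $\MM$.

Let $D=\dim\SSS$, let $|\SSS|$ be the Riemannian volume of $\SSS$, and put
\[
p_0=\tfrac D2\log(2\pi/\beta)-\log|\SSS|-F_\star .
\]
We first prove \eqref{cell} with $p_0$ in place of $p$.

Configurations that are not calm contribute at most $e^{-\frac12|R|\log^2\beta}\le e^{p_0|R|}$ to the first integral. The calm ones are covered by at most $\beta^C$ sets of the form $\{\max_x|\varphi_x|\le\Delta\}$, centered at points $g$ of a net in $\MM$. On such a set:
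\begin{itemize}
\item $\beta\HH_R=\frac\beta2\langle\varphi,(A_g^R+\zeta)\varphi\rangle+O(1)$, since $\beta\Delta^3\ell^d$ and $\beta\zeta\Delta^2\ell^d$ are bounded;
\item $\dd S$ is within a constant factor of $|\SSS|^{-|R|}\dd\varphi$;
\item $|R|\xi_R\le|R|(F(g)-F_\star)+O(1)$, by (A2).
\end{itemize}
Extending the Gaussian integral to all $\varphi$ and applying Lemma~\ref{lemdet}, we bound the contribution of this set by $\exp\{p_0|R|+C\ell^{d-1}\log\beta\}$. Summing over the net does not change the form of this bound.

For the second inequality, let $B$ be the Hessian of $\HH^j_R$ at $g_j$. The pinning and the Poincar\'e inequality give $B\ge c\ell^{-2}$. Under the Gaussian measure with covariance $(\beta B)^{-1}$, each coordinate therefore has variance at most $C\ell^2/\beta\le C\Delta^2/\ell^2$. Hence $\max_x|\varphi_x|\le\Delta$ has probability at least $\frac12$. Restricting to this set yields
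\[
Z_R^j\ge c\,|\SSS|^{-|R|}(2\pi/\beta)^{D|R|/2}\det(B+\zeta)^{-1/2}.
\]
Since $B-A^R_{g_j}$ has rank $O(\ell^{d-1})$, Lemma~\ref{lemdet} shows that the right-hand side is at least $\exp\{p_0|R|-C\ell^{d-1}\log\beta\}$.

Finally, \eqref{additive} implies $\log Z_R^j\le p|R|\le\log Z_R$. Thus $|p-p_0|\le C\ell^{-1}\log\beta$, and \eqref{cell} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}
We decompose a tetrahedron into symmetry modes, as in \cite{Yan}. Let
\[
\varepsilon^\emptyset=(1,1,1,1),\quad\varepsilon^0=(1,1,-1,-1),\quad\varepsilon^1=(1,-1,1,-1),\quad\varepsilon^2=(1,-1,-1,1).
\]
For a function $X$ on a tetrahedron put $\widehat X_b=\frac12\sum_i\varepsilon^b_iX_i$, where $i$ is the sublattice index. The sum of $X_iY_j+X_jY_i$ over the two bonds of type $a$ equals $\sum_b\pm\widehat X_b\widehat Y_b$, with the plus sign exactly for $b=\emptyset$ and $b=a$. Use also $\sum_a\gamma_a=0$ and $\sum_b|\widehat S_b|^2=4$. The energy of a tetrahedron, increased by $12J_\pm$, then becomes
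\begin{multline}\label{W}
\WW=\bigl(3J_\pm+\tfrac32J_{zz}\bigr)(\widehat S^z_\emptyset)^2+\sum_{a=0}^2\Bigl\{\bigl(3J_\pm-\tfrac12J_{zz}\bigr)(\widehat S_a^z)^2+4J_\pm|\widehat S_a^+|^2\\
+2J_{\pm\pm}\re\bigl[\gamma_a(\widehat S_a^+)^2\bigr]-4J_{z\pm}\widehat S_a^z\re\bigl[\bar\gamma_a\widehat S_a^+\bigr]\Bigr\}.
\end{multline}
After the substitution $\widehat S_a^+=\gamma_a(x+\ii y)$ and $\widehat S^z_a=z$, the brace reads
\[
(3J_\pm-\tfrac12J_{zz})z^2+(4J_\pm+2J_{\pm\pm})x^2+(4J_\pm-2J_{\pm\pm})y^2-4J_{z\pm}zx .
\]
So \eqref{JJ} says precisely that $\WW$ is positive definite in all modes other than $\widehat S^+_\emptyset$, on which it does not depend. In particular, $\JJ$ is open and convex. For $J\in\JJ$, the function $\WW$ is comparable to the squared distance of the four spins from the circle \eqref{circle}.

\smallskip
\emph{Verification of (A1).} Label the up tetrahedra by $x\in\Z^3$, and let $S_x$ collect the four spins of tetrahedron $x$. With a suitable basis, each down tetrahedron consists of spin $0$ of some $x$ and spin $i$ of $x+\hat e_i$, $i=1,2,3$. Let $\tilde h_x$ be the value of $\WW$ on this down tetrahedron, plus one quarter of its values on the four adjacent up tetrahedra. Then $\sum_x\tilde h_x$ is the Hamiltonian up to a constant, and $\tilde h_x$ obeys \eqref{A1} with $\{x,x+\hat e_1,x+\hat e_2,x+\hat e_3\}$ in place of the cube. Now put
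\[
h_x=\tilde h_x-\epsilon_0\sum_{i=1}^3|S_x-S_{x+\hat e_i}|^2+\frac{\epsilon_0}4\sum_{\langle y,y'\rangle\subset x+Q}|S_y-S_{y'}|^2 .
\]
The added terms cancel in the sum over $x$, and \eqref{A1} holds when $\epsilon_0>0$ is small.

\smallskip
\emph{Analyticity.} Write $S_i^+=(1-z_i^2)^{1/2}e^{\ii(\alpha+u_i)}$ and $S_i^z=z_i$. To leading order $\widehat S_a^+=\ii e^{\ii\alpha}\widehat u_a$. The quadratic part of $\WW$ is thus a positive definite form in the seven variables $\widehat u_0,\widehat u_1,\widehat u_2,\widehat z_\emptyset,\widehat z_0,\widehat z_1,\widehat z_2$, with coefficients analytic in $(\alpha,J)$.

At momentum $k$, the map from $(u,z)$ to these variables on the up and down tetrahedra does not depend on $(\alpha,J)$, and it is injective for $k\ne0$. Up to an additive constant, $2F$ is therefore the average over $k$ of the log-determinant of a positive definite matrix, analytic in $(\alpha,J)$, compressed to a $k$-dependent subspace. These integrands are analytic and bounded in a complex neighborhood of any given $(\alpha,J)$, uniformly in $k$. Hence $F$ is analytic.

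\smallskip
\emph{A dual formula.} Let $J_{z\pm}=0$. The $z$-modes then decouple and do not feel $\alpha$. The $u$-modes contribute $4J_\pm\sum_a\lambda_a\widehat u_a^2$ per tetrahedron, where
\[
\lambda_a=1-\eta\cos\bigl(2\alpha+\tfrac{2\pi a}3\bigr)\qquad\text{and}\qquad\eta=\frac{J_{\pm\pm}}{2J_\pm}\in(-1,1).
\]
The elementary symmetric polynomials of the $\lambda_a$ are
\begin{equation}\label{elem}
e_1=3,\qquad e_2=3-\tfrac34\eta^2,\qquad e_3=1-\tfrac34\eta^2-\tfrac14\eta^3\cos6\alpha .
\end{equation}
Only $e_3$ varies with $\alpha$, so we want to show that $F$ increases with $e_3$. (For the device of differentiating in such variables, compare \cite{JM}.)

Let $\mathsf D_k\colon\mathbb C^4\to\mathbb C^6$ send a Bloch wave $u$ to its modes $\widehat u_0,\widehat u_1,\widehat u_2$ on the up and down tetrahedra. Let $\Pi_a$ project on the two modes with index $a$, and put $\Lambda=\sum_a\lambda_a\Pi_a$. For $k\ne0$, let $\mathsf N_k$ be an isometry from $\mathbb C^2$ onto the orthogonal complement of the range of $\mathsf D_k$. The $2\times2$ matrices $R_a=\mathsf N_k^*\Pi_a\mathsf N_k$ are nonnegative and sum to the identity. Write $R(w)=\sum_aw_aR_a$. Jacobi's identity for complementary minors gives
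\begin{equation}\label{Jacobi}
\det(\mathsf D_k^*\Lambda\mathsf D_k)=\det(\mathsf D_k^*\mathsf D_k)\det\Lambda\,\det(\mathsf N_k^*\Lambda^{-1}\mathsf N_k)=\det(\mathsf D_k^*\mathsf D_k)\det R(w),
\end{equation}
where $w_a=e_3/\lambda_a$. Up to a constant, $2F$ thus equals
\[
\Psi(w)=\int\frac{\dd k}{(2\pi)^3}\log\det R(w).
\]
Formula \eqref{Jacobi} holds for all positive $\lambda$, and every positive $w$ arises from some $\lambda$. The symmetries of the lattice permute the three bond types in all possible ways. Hence $\Psi$ is a symmetric function.

\begin{lemma}\label{lemslope}
There is a $\varsigma>0$ such that, whenever all entries of $w$ lie in $[x,y]\subset(0,\infty)$ and $w_a<w_b$,
\begin{equation}\label{slope}
\frac\varsigma{y^2}\le\frac{\partial_a\Psi(w)-\partial_b\Psi(w)}{w_b-w_a}\le\frac\varsigma{x^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $2\varsigma$ be the $k$-average of $\tr(R_a-R_b)^2$. This is minus the second derivative of $\Psi$ at $(1,1,1)$ in the direction $\hat e_b-\hat e_a$, so it does not depend on the pair $a\ne b$. At a general $w$, minus that derivative is the average of $\tr[(R(w)^{-1}(R_a-R_b))^2]$. Since $x\le R(w)\le y$, it lies between $2\varsigma/y^2$ and $2\varsigma/x^2$. By symmetry, $\partial_a\Psi=\partial_b\Psi$ at the point where $w_a$ and $w_b$ are both replaced by their mean. Integrating from that point gives \eqref{slope}.

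Suppose $\varsigma=0$. By continuity, $R_0=R_1=R_2=\frac13$ for every $k\ne0$. Then \eqref{Jacobi} shows that $\mathsf D_k^*\Lambda\mathsf D_k$ is invertible for $\lambda=(0,1,1)$ and all $k\ne0$. But for this $\lambda$, any $u$ that vanishes on sublattices $2$ and $3$ and is constant along each chain of $01$-bonds is a zero mode. Such Bloch waves exist for a whole plane of momenta, a contradiction.
\end{proof}

\emph{Proof of \eqref{sixfold}.} Suppose $\eta\ne0$ and $\sin6\alpha\ne0$. Then the $w_a$ are distinct; call them $x<z<y$. They are the roots of
\[
P(X)=X^3-e_2X^2+e_1e_3X-e_3^2 .
\]
Differentiating with respect to $e_3$ at fixed $e_1$ and $e_2$, we find
\[
\frac{\dd w_a}{\dd e_3}=\frac{e_1(w_\star-w_a)}{P'(w_a)},\qquad\text{where}\quad w_\star=\frac{2e_3}{e_1}=\frac2{x^{-1}+z^{-1}+y^{-1}}<y .
\]
These three derivatives sum to zero. Let $\rho_1$ and $\rho_2$ be the quotients in \eqref{slope} for the pairs $(x,z)$ and $(z,y)$. Then
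\[
\frac{\dd\Psi}{\dd e_3}=e_1\,\frac{(w_\star-x)\rho_1+(y-w_\star)\rho_2}{y-x}.
\]
If $w_\star\ge x$, this is at least $e_1\varsigma/y^2$. If $w_\star<x$, we use $\rho_1\le\varsigma/x^2$ and $\rho_2\ge\varsigma/y^2$ to get
\[
\frac{\dd\Psi}{\dd e_3}\ge e_1\varsigma\,\frac{w_\star(x+y)-xy}{x^2y^2}\ge\frac{e_1\varsigma}{3y^2}.
\]
The last step holds because $z^{-1}\le x^{-1}$ implies $w_\star(x^{-1}+y^{-1})\ge1+x/(3y)$. Since $y\le4$, the derivative $\dd F/\dd e_3$ is bounded below by a positive constant. Together with \eqref{elem}, this proves \eqref{sixfold}. \qed

\section{Proof of phase coexistence}\label{sec4}

We return to the general setting. The remaining scales are
\[
\kappa=\beta^{-1/(10d(s+1))}\qquad\text{and}\qquad L=\text{the least multiple of $4\ell$ above }\kappa^{-s}\sqrt\beta .
\]
With $\theta=1-\frac1{2d}$ we put
\begin{equation}\label{scales2}
\sigma=\sqrt\beta L^{d-1},\qquad\tau=\sigma\kappa\log^2\beta,\qquad G=\sigma\kappa^\theta .
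\end{equation}
Here $\tau$ will bound the cost of gluing, and $G$ is the loss in a bad block. Since $\epsilon\ll\kappa^{s+1}$, we have
\begin{equation}\label{order}
\epsilon L^d\ll\sigma\kappa\ll\tau\ll G,\qquad G\asymp\kappa^{s+\theta}L^d,\qquad G\ge\beta .
\end{equation}

\subsection{Good and bad blocks}
A \emph{tile} is a set $Lt+\{0,\dots,L-1\}^d$ with $t\in\Z^d$. The \emph{block} at the \emph{vertex} $t\in\Z^d$ is $B_t=Lt+\{-L,\dots,L-1\}^d$. It consists of $2^d$ tiles, and we call $t$ a corner of each of them. Two vertices are \emph{adjacent} if their $\ell^\infty$-distance is one, that is, if their blocks share a tile. Connectedness of sets of vertices always refers to this adjacency.

For a finite $A\subset\Z^d$ and $x\in A$, let $E_x^A$ be the sum of the $h_y$ over the cubes with $x\in y+Q\subset A$. Define
\begin{equation}\label{Y}
Y^j(A)=\sum_{x\in A}\bigl(|S_x-g_j|+\Delta\bigr)\bigl(1+\beta E_x^A\bigr).
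\end{equation}
This depends only on the spins in $A$, and it increases with $A$.

\begin{definition}
A subset $A$ of a block is \emph{$j$-good} if $Y^j(A)\le\kappa L^d$. A block is \emph{bad} if it is not $j$-good for any $j$.
\end{definition}

Subsets of a $j$-good set are $j$-good. No tile is good for two different values of $j$.

\begin{lemma}\label{lembad}
For every block $B$ we have $Z_B(B\text{ is bad})\le e^{p|B|-G}$.
\end{lemma}

\begin{proof}
In each coordinate direction, cut $B$ either at the even or at the odd multiples of $\ell$. This gives $2^d$ partitions of $B$ into cells, and each cube in $B$ lies in a cell of at least one of them. Let
\[
X=2^{-d}\sum_R|R|\,\xi_R,
\]
where $R$ runs over the cells of all these partitions. By H\"older's inequality and Theorem~\ref{thm3}, $\int e^{-\beta\HH_B+X}\dd S\le e^{(p+\epsilon)|B|}$. In view of \eqref{order}, it suffices to show that $B$ is good whenever $X\le2G$. So assume $X\le2G$.

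In any cell, $\delta(S_x)\le C\xi_R^{1/s}$. By Jensen's inequality,
\begin{equation}\label{deltasum}
\sum_{x\in B}\delta(S_x)\le CL^d(X/L^d)^{1/s}\le C\kappa^{1+\theta/s}L^d .
\end{equation}
Fix $\kappa_0>0$ so that the points $g_i$ are at least $4\kappa_0$ apart. By \eqref{deltasum}, there is a $j$ such that at least $|B|/(2q)$ sites have $|S_x-g_j|\le\kappa_0$. Let
\[
\Phi_x=\min\bigl\{1,(2-|S_x-g_j|/\kappa_0)_+\bigr\}.
\]

We claim that in each cell
\begin{equation}\label{TVcell}
\sum_{\langle x,y\rangle\subset R}|\Phi_x-\Phi_y|\le C\beta^{-1/2}(\log\beta)\,|R|\,\xi_R .
\end{equation}
By the Cauchy-Schwarz inequality, the left-hand side is at most $C(|R|\HH_R)^{1/2}$. If $R$ is not calm, this equals $C|R|(2\xi_R/\beta)^{1/2}$, and $\xi_R\ge1$. If $R$ is calm and $\xi_R>c_0\kappa_0^s$, it is at most $C|R|\beta^{-1/2}\log\beta$. In the remaining case all spins of $R$ are within $\kappa_0$ of the same minimizer, and so $\Phi$ is constant on $R$. This proves \eqref{TVcell}.

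Summing over cells, the total variation of $\Phi$ in $B$ is at most $C\kappa^\theta L^{d-1}\log\beta$. Hence, for some $u\in(0,1)$, at most this many bonds of $B$ leave the set $U=\{x\in B\colon\Phi_x>u\}$. The isoperimetric inequality in a box \cite{BL} states that the number of such bonds is at least $c\min\{|U|,|B\setminus U|\}^{1-1/d}$. Since $|U|\ge|B|/(2q)$, we must have
\[
|B\setminus U|\le C\kappa^{\theta d/(d-1)}L^d\log^2\beta .
\]
On $U$ the nearest minimizer is $g_j$. Together with \eqref{deltasum}, this gives
\begin{equation}\label{L1}
\sum_{x\in B}|S_x-g_j|\le C\bigl(\kappa^{1+\theta/s}+\kappa^{\theta d/(d-1)}\log^2\beta\bigr)L^d .
\end{equation}

It remains to include the energy weights. We have
\[
Y^j(B)\le C\sum_R\bigl(|R|+\beta\HH_R\bigr)\Bigl(\Delta+\max_{x\in R}|S_x-g_j|\Bigr).
\]
A cell that is not calm contributes at most $C|R|\xi_R$. In a calm cell, the maximum exceeds the average by less than $\Delta$. Therefore
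\[
Y^j(B)\le CX+C\log^2\beta\,\Bigl(\Delta L^d+\sum_{x\in B}|S_x-g_j|\Bigr).
\]
Both exponents of $\kappa$ in \eqref{L1} exceed one, while $\Delta$ and $X/L^d$ are smaller than $\kappa$ by a power of $\beta$. So $Y^j(B)\le\kappa L^d$.
\end{proof}

\subsection{Gluing}
Let $A$ be a finite union of tiles. A vertex $t$ is \emph{interior} to $A$ if $B_t\subset A$. It belongs to the \emph{boundary} $\partial A$ if $B_t$ meets both $A$ and its complement.

For a probability measure $\nu$ on $\SSS^A$ with density $\varrho$, write $\nu(\cdot)$ for the expectation and put
\[
\Ent(\nu)=-\int\varrho\log\varrho\,\dd S\le0,\qquad\FF_A(\nu)=\Ent(\nu)-\beta\nu(\HH_A).
\]
The Gibbs variational principle gives $\FF_A(\nu)\le\log Z_A$, and similarly for the pinned Hamiltonians. The marginal of $\nu$ on $A'\subset A$ is denoted by $\nu_{A'}$.

Pinned regions can be joined for free, by \eqref{additive}. The next lemma bounds the cost of pinning.

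\begin{lemma}\label{lemglue}
Suppose $\nu$ has a bounded density and $\nu(Y^j(B_t\cap A))\le2\kappa L^d$ for all $t\in\partial A$. Then
\begin{equation}\label{glue}
\log Z_A^j\ge\FF_A(\nu)-C\sigma\kappa(\log\beta)\,|\partial A| .
\end{equation}
\end{lemma}

\begin{proof}
Write $g=g_j$, and let $\dep(x)$ be the $\ell^\infty$-distance from $x\in A$ to the complement of $A$. If $\dep(x)\le L/3$, then $x$ and all cubes containing it lie in $B_t$ for some $t\in\partial A$; take for $Lt$ a nearest point of $L\Z^d$.

\smallskip
\emph{Step 1: Replacing an outer layer.} Fix $r\in\{\ell,2\ell,\dots,L/4\}$. Let $W=\{x\in A\colon\dep(x)\le r\}$ and $A'=A\setminus W$. The set $W$ is a disjoint union of cells, and $|W|\le CL^d|\partial A|$. Subadditivity of entropy gives $\FF_A(\nu)\le\FF_{A'}(\nu_{A'})+\log Z_W$. Using \eqref{additive} and Theorem~\ref{thm3}, we get
\begin{equation}\label{step1}
\FF_A(\nu)-\log Z_A^j\le\FF_{A'}(\nu_{A'})-\log Z^j_{A'}+C\epsilon L^d|\partial A| .
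\end{equation}

\emph{Step 2: A trial measure on $A'$.} Let $S$ have law $\nu$. For $x\in A'$ put $\rho_x=(\dep(x)-r-1)/\sqrt\beta$, and let
\[
U=\{x\in A'\colon|S_x-g|\ge\rho_x\}.
\]
Only the spins in $U$ will be changed. The set $U$ contains every site of depth $r+1$, and no site of depth above $L/3$. Let $u_x\in\R^{nm}$ be the point nearest to $S_x$ in the ball with center $g$ and radius $\rho_x$. Then $u_x=S_x$ off $U$, and for $x,y$ in a common cube
\begin{equation}\label{ulip}
|u_x-u_y|\le|S_x-S_y|+\beta^{-1/2}.
\end{equation}

We next return $u_x$ to the ground-state manifold. Let $P$ be the orthogonal projection on $\mathcal E$. For $o\in\mathcal E$ with $|o|\le\frac12$, let $\pi_o(u)$ be the point where the ray from $o$ through $Pu$ meets $\MM$. (If $Pu=o$, choose any point of $\MM$.) This map fixes $\MM$, and
\[
|\pi_o(u)-\pi_o(u')|\le C\min\bigl\{1,|u-u'|/|Pu-o|\bigr\}.
\]
Choose $o$ uniformly at random. Since $\dim\mathcal E\ge2$, the square of the right-hand side has at worst a logarithmically divergent average, and so
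\begin{equation}\label{HKL}
\E_o|\pi_o(u)-\pi_o(u')|^2\le C\bigl(|u-u'|^2+\beta^{-1}\bigr)\log\beta .
\end{equation}
Now let $S'_x=S_x$ for $x\in A'\setminus U$. For $x\in U$, let $S'_x$ be uniform on the set of points of $\SSS$ within $\beta^{-1/2}$ of $\pi_o(u_x)$, independently for different $x$.

\smallskip
\emph{Step 3: Energy.} Consider a cube $y+Q\subset A'$ that meets $U$. We claim that
\begin{equation}\label{energy}
\E\,\beta h_y(S')\le C\bigl(1+\beta h_y(S)\bigr)\log\beta,
\end{equation}
where the expectation is over $o$ and the added noise. By \eqref{A1}, there is a $g'\in\MM$ within $C\sqrt{h_y(S)}$ of all the $S_x$ in the cube.

If the cube lies in $U$, then \eqref{ulip} and \eqref{HKL} control the distances between the points $\pi_o(u_x)\in\MM$, and \eqref{energy} follows from \eqref{A1}. Otherwise $u_x=S_x$ at some site of the cube. By \eqref{ulip}, all the $u_x$ are then within $C\sqrt{h_y(S)}+\beta^{-1/2}$ of $g'=\pi_o(g')$, and \eqref{energy} follows in the same way.

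The pinning terms of $\HH^j_{A'}$ involve only sites of depth $r+1$. There $\pi_o(u_x)=g$, so they contribute at most $C|U|$ to $\beta\HH^j_{A'}(S')$.

\smallskip
\emph{Step 4: Entropy.} Fix $o$. Conditioning lowers entropy, and each resampled spin has conditional entropy at least $-C\log\beta$ given $S$. Hence
\[
\Ent(S')\ge\Ent(S_{A'\setminus U}\mid U)-C(\log\beta)\,\nu(|U|).
\]
On the other hand, entropies relative to a probability measure are nonpositive, so
\[
\Ent(\nu_{A'})\le H(U)+\Ent(S_{A'\setminus U}\mid U),
\]
where $H(U)$ is the Shannon entropy of the random set $U$. A Bernoulli variable with mean $a$ has entropy at most $a\log\beta+\beta^{-1}$. Therefore $H(U)\le\nu(|U|)\log\beta+C\beta^{-1}L^d|\partial A|$.

\smallskip
\emph{Step 5: Averaging over the depth.} Use the law of $S'$ in the variational principle for $Z^j_{A'}$, and average over $o$. With \eqref{step1} and Steps 3 and 4, we obtain
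\[
\FF_A(\nu)-\log Z_A^j\le C(\log\beta)\,\nu\Bigl(\sum_{x\in U}(1+\beta E_x^A)\Bigr)+C\epsilon L^d|\partial A| .
\]
The left-hand side does not depend on $r$. A given $x$ lies in $U$ only when $r$ belongs to an interval of length $\sqrt\beta|S_x-g|$. For uniformly chosen $r$, this has probability at most $4\sqrt\beta L^{-1}(|S_x-g|+\Delta)$. So the average over $r$ of the sum over $U$ is at most
\[
4\sqrt\beta L^{-1}\sum_{t\in\partial A}Y^j(B_t\cap A).
\]
The hypothesis and \eqref{order} now give \eqref{glue}.
\end{proof}

\subsection{A substitute for chessboard estimates}
A \emph{labeling} is a map $\omega\colon\Z^d\to\{0,1,\dots,q\}$ such that adjacent vertices with nonzero labels have equal labels. Its \emph{contours} are the connected components of $\{\omega=0\}$. A finite contour $\Gamma$ \emph{encloses} $t$ if $t$ is not in the infinite component of $\Z^d\setminus\Gamma$.

We use two standard facts. At most $C^n$ connected sets of size $n$ contain a given vertex. And if $\Gamma$ is finite and connected and $K$ is a component of its complement, then the vertices of $K$ adjacent to $\Gamma$ form a connected set \cite{Timar}.

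\begin{lemma}\label{lemtop}
Suppose that all contours of a labeling are finite.
\begin{enumerate}
\item[(1)] If $\Gamma$ is a contour and $K$ is a component of its complement, then the vertices of $K$ adjacent to $\Gamma$ have a common nonzero label $i(K)$.
\item[(2)] If neither $t$ nor $t'$ is enclosed by a contour, then $\omega_t=\omega_{t'}\ne0$.
\item[(3)] A contour $\Gamma$ that encloses $t$ contains $t+k\hat e_1$ for some $0\le k<|\Gamma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the fact just quoted. For (2), take a path from $t$ to $t'$. If it meets a contour $\Gamma$, then its first entry is from, and its last exit is into, the infinite component of the complement. Reroute it along the connected set of vertices of that component adjacent to $\Gamma$. After finitely many such steps the path has only nonzero labels. For (3), note that $\Gamma$ meets both half-lines from $t$ parallel to $\hat e_1$.
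\end{proof}

\begin{definition}
A \emph{frame} $(V,\bar\omega)$ is a finite union of tiles $V$, together with nonzero labels $\bar\omega_t$ on all vertices not interior to $V$, such that adjacent ones agree. A configuration on $V$ is \emph{admissible} if $B_t\cap V$ is $\bar\omega_t$-good for every $t\in\partial V$.
\end{definition}

An admissible configuration extends $\bar\omega$ to all vertices: an interior vertex gets the label $j$ if its block is $j$-good, and $0$ if its block is bad. The result is a labeling, because a tile is good for at most one $j$. All its contours consist of interior vertices.

Let $Z(V,\bar\omega;\Gamma_1,\dots,\Gamma_k)$ be the integral of $e^{-\beta\HH_V}$ over the admissible configurations that have $\Gamma_1,\dots,\Gamma_k$ among their contours. For $k=0$ we write $Z(V,\bar\omega)$.

\begin{theorem}\label{thm5}
Let $G'=2^{-d-1}G$. For every frame, every $k\ge0$ and all distinct $\Gamma_1,\dots,\Gamma_k$,
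\begin{equation}\label{key}
Z(V,\bar\omega;\Gamma_1,\dots,\Gamma_k)\le\exp\Bigl\{p|V|+\tau|\partial V|-G'\sum_{i=1}^k|\Gamma_i|\Bigr\}.
\end{equation}
\end{theorem}

It is essential that $p$ is the true pressure. An error proportional to $|V|$, however small, would make the bound useless.

\begin{proof}
We use induction on the number $N$ of tiles in $V$. The case $N=0$ is trivial. Assume \eqref{key} for all frames with fewer than $N$ tiles and for all $k$.

\smallskip
\emph{Step 1: The case $k\ge1$.} We cut out $\Gamma=\Gamma_1$. Let $\Theta=\bigcup_{t\in\Gamma}B_t\subset V$. It contains at most $2^d|\Gamma|$ tiles. Some parity class contains at least $2^{-d}|\Gamma|$ vertices of $\Gamma$, and their blocks are disjoint. Apply Lemma~\ref{lembad} to these blocks, and the bound $Z_T\le e^{p|T|+\tau}$ to the other tiles $T$ of $\Theta$. This gives
\begin{equation}\label{theta}
Z_\Theta(B_t\text{ is bad for all }t\in\Gamma)\le\exp\bigl\{p|\Theta|-2G'|\Gamma|+2^d\tau|\Gamma|\bigr\}.
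\end{equation}

For each component $K$ of $\Z^d\setminus\Gamma$, let $V_K$ be the union of the tiles of $V$ with all corners in $K$. These sets partition $V\setminus\Theta$. There are at most $3^d|\Gamma|$ components, so the labels $i(K)$ from Lemma~\ref{lemtop}(1) can be chosen in at most $q^{3^d|\Gamma|}$ ways. Fix a choice that occurs.

A vertex of $K$ that is not interior to $V_K$ is either not interior to $V$ or adjacent to $\Gamma$. Give it its old label, which is $\bar\omega_t$ or $i(K)$ respectively. Give all vertices outside $K$ the label $i(K)$. This defines a frame $(V_K,\bar\omega_K)$.

Since subsets of good sets are good, the restriction of our configuration to $V_K$ is admissible for this frame. Each $\Gamma_i$, $i\ge2$, lies in a single $K$ and is not adjacent to $\Gamma$, so it remains a contour there. Moreover,
\[
\sum_K|\partial V_K|\le|\partial V|+3^d|\Gamma| .
\]
Now use $\HH_V\ge\HH_\Theta+\sum_K\HH_{V_K}$, the bound \eqref{theta}, and the induction hypothesis for each $V_K$. We obtain \eqref{key} with the additional factor
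\[
\exp\bigl\{\bigl(3^d\log q+(2^d+3^d)\tau-G'\bigr)|\Gamma|\bigr\},
\]
which is less than one by \eqref{order}.

\smallskip
\emph{Step 2: The case $k=0$.} Suppose, to the contrary, that
\begin{equation}\label{violate}
\log Z(V,\bar\omega)>p|V|+\tau|\partial V| .
\end{equation}
Let $\nu$ be the probability measure proportional to $e^{-\beta\HH_V}$ on admissible configurations, so that $\FF_V(\nu)=\log Z(V,\bar\omega)$. By Step 1 and \eqref{violate}, any given $\Gamma$ is a contour with $\nu$-probability at most $e^{-G'|\Gamma|}$.

Let $j$ be the label of the vertices far from $V$. By Lemma~\ref{lemtop}, for every $t$,
\[
\nu(\omega_t\ne j)\le\sum_{n\ge1}nC^ne^{-G'n}\le e^{-G'/2}.
\]
Always $Y^j(B_t\cap V)\le C\beta L^d$, and $G\ge\beta$. Hence $\nu(Y^j(B_t\cap V))\le2\kappa L^d$ for all $t$. Lemma~\ref{lemglue} therefore applies to \emph{every} union of tiles $A\subset V$:
\begin{equation}\label{pieces}
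\log Z_A^j\ge\FF_A(\nu_A)-C\sigma\kappa(\log\beta)|\partial A| .
\end{equation}

We now fill space with such pieces. Give the translates $V+Lz$, $z\in\Z^d$, independent arrival times, uniform on $[0,1]$. Assign each tile to the first translate that covers it. Let $A_z$ be the union of the tiles assigned to $V+Lz$, and put $A=A_0\subset V$.

The sets $A_z$ partition $\Z^d$, and each is distributed as a translate of $A$. When $z$ ranges over a large box, their union differs from a box only in a layer of bounded width. By \eqref{additive} and the definition of $p$,
\begin{equation}\label{fill}
\E\log Z_A^j\le pL^d .
\end{equation}

Each tile is covered by exactly $N$ translates, so each tile of $V$ belongs to $A$ with probability $1/N$. Since $h\ge0$, this gives $\E\,\nu(\HH_A)\le\nu(\HH_V)/N$. Next, order the tiles of $V$. By the chain rule, and because conditioning lowers entropy,
\[
\Ent(\nu_A)\ge\sum_{T\subset A}\Ent\bigl(S_T\mid\text{the spins in all tiles of $V$ preceding $T$}\bigr).
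\]
Thus $\E\Ent(\nu_A)\ge\Ent(\nu)/N$.

Finally, at least $N$ translates of $V$ meet the block $B_0$, and exactly $|\partial V|$ of them fail to contain it. If the first to arrive contains $B_0$, then the vertex $0$ is on the boundary of no piece. In any case it is on the boundary of at most $2^d$ pieces. By translation invariance,
\[
\E|\partial A|=\E\,\#\{z\colon0\in\partial A_z\}\le2^d|\partial V|/N .
\]

Insert these three bounds into \eqref{pieces}, use \eqref{fill}, and multiply by $N$. The result is
\[
p|V|\ge\log Z(V,\bar\omega)-C\sigma\kappa(\log\beta)|\partial V| .
\]
Since $\tau=\sigma\kappa\log^2\beta$, this contradicts \eqref{violate}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mu$ be a translation-invariant Gibbs state. Label each vertex by the type of its block, with $0$ for bad blocks. Let $\mathcal A_n(t)$ be the local event that $t$ belongs to a connected set of $n$ vertices labeled $0$. We first show that
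\begin{equation}\label{tail}
\mu(\mathcal A_n(t))\le e^{-G'n/2},\qquad n\ge1 .
\end{equation}

Let $V$ be a box of equal sides made of $N$ tiles, and let $V_0$ be $V$ without its outermost layer of tiles. We keep $\beta$ and $n$ fixed and send $N\to\infty$. Let $\mathcal X$ count the vertices $t$ for which $\mathcal A_n(t)$ occurs, among those whose $n$-neighborhood consists of vertices interior to $V_0$. By Jensen's inequality and the DLR equations,
\[
e^{\mu(\mathcal X)}\le\mu(e^{\mathcal X})\le e^{-p|V|+o(N)}\int e^{\mathcal X-\beta\HH_{V_0}}\dd S .
\]
Confining the spins in $V\setminus V_0$ to within $1/\beta$ of $g_1$ costs a factor $e^{o(N)}$. It makes the configuration admissible for the frame $(V,\bar\omega\equiv1)$. In that frame,
\[
e^{\mathcal X}\le\prod_{\Gamma\colon|\Gamma|\ge n}\bigl(1+e^{|\Gamma|}\mathbf 1_{\{\Gamma\text{ is a contour}\}}\bigr),
\]
where $\Gamma$ runs over connected sets of interior vertices. Expand the product and apply Theorem~\ref{thm5} to each term. This yields
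\[
\mu(\mathcal X)\le o(N)+N\sum_{i\ge n}\bigl(Ce^{1-G'}\bigr)^i .
\]
Dividing by $N$ proves \eqref{tail}.

It follows that all contours are finite almost surely. By Lemma~\ref{lemtop}(3), a given vertex is enclosed with probability at most $\sum_{n\ge1}e^{-G'n/2}$. So by Lemma~\ref{lemtop}(2),
\begin{equation}\label{LRO}
\mu(\omega_0=\omega_t\ne0)\ge1-4e^{-G'/2}\qquad\text{for all }t .
\end{equation}
Let $\bar S_t$ be the average of $S_x$ over $B_t$. On $\{\omega_t=j\}$ we have $|\bar S_t-g_j|\le\kappa$. Hence \eqref{LRO} gives $\mu(|\bar S_0-\bar S_t|)\le3\kappa$ for all $t$.

Now let $\mu$ be ergodic. Averaging over $t$ in a large box and using the ergodic theorem, we get $\mu(|\bar S_0-\mu(S_0)|)\le3\kappa$. With positive probability, both $\omega_0\ne0$ and $|\bar S_0-\mu(S_0)|\le12\kappa$ hold. Thus $|\mu(S_0)-g_j|\le13\kappa$ for some $j$. Since $|S_0|=|g_j|$,
\[
\mu\bigl(|S_0-g_j|^2\bigr)=2g_j\cdot\bigl(g_j-\mu(S_0)\bigr)\le C\kappa,
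\]
which is \eqref{main}. The last assertion of the theorem follows because every translation-invariant Gibbs state is a mixture of ergodic Gibbs states \cite[Chapter~14]{Georgii}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The Hamiltonian \eqref{Ham} is invariant under three operations:
\begin{itemize}
\item the reversal $S\mapsto-S$;
\item a lattice rotation that permutes the bond types cyclically, combined with a rotation of all spins by $2\pi/3$ about the $z$-axis;
\item a lattice reflection that exchanges types $1$ and $2$, combined with $S^+\leftrightarrow S^-$.
\end{itemize}
They preserve $F$ and the class of ergodic Gibbs states. On the circle they generate the maps $\alpha\mapsto\pm\alpha+k\pi/3$.

Let $\mathcal N$ be the set of $J\in\JJ$ for which $F(0)=F(\pi/6)$. By Theorem~\ref{thm4}, this is the zero set of a nontrivial analytic function on a connected open set. It is therefore relatively closed and null. For $J\notin\mathcal N$, the function $F$ is analytic and nonconstant on the circle. It thus has finitely many minima, each of finite order, and (A2) holds.

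By Theorem~\ref{thm1}, every ergodic Gibbs state points along a minimizer. At least one such state exists, since the spin space is compact and the interaction is continuous and of finite range. Its images under the symmetries point along at least six different directions. This proves (1).

For (2), let $J_{z\pm}=0$ and $J_{\pm\pm}\ne0$. By \eqref{sixfold}, the minimizers of $F$ are exactly the points $\alpha_\star+k\pi/3$, and $F''>0$ there. By symmetry these points are critical for all couplings. Since $F$ depends continuously on $J$ in the $C^2$ norm, they remain the only minimizers in a neighborhood of $J$. They form a single orbit of the symmetry group, so each of them occurs.
\end{proof}

\end{document}
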